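\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,left=3cm,right=2cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{indentfirst}
\newtheorem{de}{Definition}
\newtheorem{pro}{Proposition}
\newtheorem{teo}{Theorem}
\newtheorem{rem}{Remark}
\newtheorem{lem}{Lemma}
\newtheorem{exa}{Example}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\gp}{\mathbb{P}}
\newcommand{\gq}{\mathbb{Q}}
\newcommand{\gc}{\mathbb{C}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\ord}{\operatorname{ord}}

\title{\bf On the Characterization of Plane Foliations with a
Liouvillian or Elementary First Integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Darboux \cite{dar} showed how to integrate a polynomial differential
equation $a\,dx+b\,dy=0$ by means of its invariant algebraic curves.
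Poincar\'e \cite{poi} pointed out that such methods give a criterion
only when the degrees involved can be bounded, and he looked for a
bound in terms of the degree of the equation and the exponents of its
singular points. A century later, Prelle and Singer \cite{p-s} and
Singer \cite{sin} proved that integrating factors of Darboux type
account for all the equations with an elementary or Liouvillian first
integral. For want of a degree bound, they left open the problem of
deciding whether a given equation has such an integral. Later
algorithms, like that of Ch\`eze and Combot \cite{c-c}, take the bound
as part of the input.

Bounds are known under restrictions on the singularities
\cite{car,wal,gm2} or on the genus of the leaves \cite{p-sv}, and
there are algorithms for special first integrals \cite{fgm}. Galindo
and Monserrat \cite{gm} characterized the non-degenerate foliations
with a rational first integral, by conditions in which its degree is
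an unknown. The closest result to ours is due to Cousin, Lins Neto and
Pereira \cite{clp}: a foliation of degree $r\geq 2$ with a Liouvillian
but no rational first integral has \emph{some} invariant curve of
degree at most $12(r-1)$. An integrating factor may, however, involve
all the invariant curves. On the negative side, Lins Neto \cite{l-n}
showed that the degree of a rational first integral cannot be bounded
by the data that Poincar\'e had in mind.

We prove that those data do bound the \emph{integrating factor}. Our
main result, Theorem \ref{principal}, says that a plane foliation with
arbitrary singularities has a Liouvillian first integral if and only
if it has a Darboux integrating factor of degree at most $B$. The
number $B$ is computed from the degree of the foliation and numerical
data of its reduction of singularities. The same number bounds all the
invariant curves of a foliation with a Liouvillian but no rational
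first integral. It follows that \emph{the existence of a Liouvillian
first integral is decidable} when the coefficients are algebraic
numbers. In Theorem \ref{elemental} we deduce that \emph{the existence
of an elementary first integral is decidable} too. This solves the
problems left open in \cite{p-s} and \cite{sin}.

The proof has three cases. Proposition \ref{racional} treats
foliations with a rational first integral. There, a Wronskian shows
that a fibre of bounded multiplicities has at most one component of
large degree. Wronskians were used by Arakelov \cite{ara} for families
of curves and by Pereira \cite{per} for foliations, and the inequality
we get is akin to Zhang's \cite{zha} for semistable fibrations.
Proposition \ref{algebraico} treats the other foliations with an
algebraic integrating factor, and Proposition \ref{lineal} the
remaining ones. In these two cases we follow the idea, found in
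\cite{clp}, of producing pluricanonical sections that vanish on
invariant curves. The last case rests on the structure theorem of
Cousin and Pereira \cite{c-p}.

\section{Plane foliations and Liouvillian integrability}

Let $\cf$ be a foliation of degree $r$ on the complex projective
plane, given in an affine chart by $\omega=a\,dx+b\,dy$, with $a,b$
coprime polynomials. We refer to \cite{brun} for the basic theory.

\begin{de}
{\rm An {\it integrating form} of $\cf$ is a closed rational 1-form
$\eta$ such that $d\omega=\eta\wedge\omega$. Its {\it degree} is that
of its polar divisor in $\gp^2$. We call $\eta$ {\it algebraic} if it
has simple poles and rational residues, that is, if
$\eta=-\frac1k\frac{dR}{R}$ for some rational function $R$ and some
positive integer $k$. In this case $R^{1/k}\omega$ is closed.}
\end{de}

A closed rational 1-form on $\gp^2$ can be written
$\sum \alpha_j\,df_j/f_j+dg$. So the functions $\exp(-\int\eta)$ are
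the Darboux integrating factors $e^{-g}\prod f_j^{-\alpha_j}$.

If $\varphi\omega$ is closed for some algebraic function
$\varphi\neq0$, the average of $-d\varphi/\varphi$ over the conjugates
of $\varphi$ is an algebraic integrating form. Similarly, if $\cf$ has
a non-constant algebraic first integral, some coefficient of its
minimal polynomial is a rational one. We shall use the following
results.

\begin{itemize}
\item[(J)] A foliation with infinitely many irreducible invariant
algebraic curves has a rational first integral \cite{jou}.

\item[(S)] $\cf$ has a Liouvillian first integral if and only if it
has an integrating form \cite{sin}.

\item[(PS)] If $\cf$ has an elementary first integral, it has a
non-constant one of the form $w_0+\sum \alpha_i\log w_i$, with
$\alpha_i\in\gc$ and the $w_i$ algebraic functions \cite{p-s}.

\item[(CP)] If $\cf$ has an integrating form, then either
$\varphi\omega$ is closed for some algebraic function $\varphi\ne0$,
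or $\cf$ is the pull-back, by a rational map, of a Riccati foliation
on a ruled surface that has an integrating form \cite[Th.~A]{c-p}.

\item[(D)] Let $\Delta$ be a simple normal crossing divisor on a
projective manifold $Y$. Then $H^1(Y\setminus\Delta,\gq)$ has a
functorial mixed Hodge structure, with types among $(1,0)$, $(0,1)$
and $(1,1)$. Logarithmic forms are closed,
$F^1=H^0(Y,\Omega^1_Y(\log\Delta))$ and $W_1=H^1(Y,\gq)$. Morphisms of
mixed Hodge structures are strict \cite{del}.
\end{itemize}

Let $X\to\gp^2$ be the minimal reduction of singularities of $\cf$
\cite{sei}, a composition of $s$ blow-ups. We also write $\cf$ for the
foliation on $X$. At each singular point, the eigenvalues
$\lambda_1,\lambda_2$ are not both zero, their quotient is not a
positive rational number, and there are exactly two formal
separatrices, which are smooth and transversal.

The class $L$ of a line and the total exceptional divisors
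$E_1^*,\dots,E_s^*$ form a basis of $\Pic(X)$. The normal and
canonical classes of $\cf$ are
$$N=(r+2)L-\sum l_iE_i^*,\qquad K=K_X+N,$$
for some integers $l_i\geq0$.

\begin{de}
{\rm The {\it size} of $\cf$ is the least positive integer $M$ which
is an upper bound for:
\begin{itemize}
\item[-] $r$, $s$, the $l_i$ and the number of singular points of
$\cf$ on $X$;
\item[-] the absolute values of the Camacho--Sad indices of the formal
separatrices at these points;
\item[-] the absolute values of the numerators and denominators of
those quotients $\lambda_1/\lambda_2$ that are rational.
\end{itemize}
A quantity is {\it bounded} if its absolute value is at most a
computable function of $M$. A divisor class is bounded if its
coordinates in the above basis are.}
\end{de}

\begin{lem}\label{basico}
{\rm (a)} There is a bounded ample class $H$ such that $H-K_X$, $H-2K$
and $H-L$ are ample. Set $\deg C=H\cdot C$. A curve of bounded degree
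has bounded class.

{\rm (b)} If $C,C'$ are irreducible invariant curves, possibly equal,
then $C\cdot C'$ is bounded.

Both assertions still hold, and $N$ remains bounded, after a bounded
number of further blow-ups.
\end{lem}

\begin{proof}
An irreducible curve is either exceptional, of class $E_i^*$ minus a
sum of distinct $E_j^*$ with $j>i$, or of class $eL-\sum m_iE_i^*$
with $0\leq m_i\leq e$. By Nakai's criterion, $a_0L-\sum a_iE_i^*$ is
ample if $a_i>\sum_{j>i}a_j$ for $0\leq i\leq s$. So we can take for
$H$ a large, bounded multiple of $2^sL-\sum2^{s-i}E_i^*$. Since
$e\leq\deg C$, (a) follows.

Invariant curves have normal crossings, which occur only at singular
points of $\cf$. By the Camacho--Sad formula, $C^2$ is the sum of the
indices of the branches of $C$ plus twice the number of its nodes.
This gives (b). In a further blow-up we have $l_i\leq1$, and every
invariant curve has multiplicity at most $2$ at the center. This gives
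the last assertion.
\end{proof}

Let $\eta$ be an integrating form. On a small open set $U\subset X$
write $\omega=u\,\omega_U$, where $\omega_U=i_v(dx\wedge dy)$ and $v$
is a holomorphic vector field with isolated zeros. The form
$\eta_U=\eta-du/u$ is closed and $d\omega_U=\eta_U\wedge\omega_U$,
that is,
\begin{equation}\label{div}
\eta_U(v)=\operatorname{div}v.
\end{equation}
The forms $\eta_U$ differ by holomorphic forms. Hence they have a well
defined polar divisor $\Pol(\eta)$ on $X$, and a well defined residue
$c(C)$ along each irreducible curve $C$. The degree of $\eta$ is at
most $\deg\Pol(\eta)+1$.

\begin{lem}\label{residuos}
{\rm (a)} The components of $\Pol(\eta)$ are invariant.

{\rm (b)} $N=\sum c(C)\,C$ in $H^2(X,\gc)$.

{\rm (c)} Let $\eta$ be algebraic and let $x_1=0$, $x_2=0$ be the
separatrices at a singular point, with
$v(x_i)=(\lambda_i+\cdots)x_i$. Let $c_i$ be the residue of $\eta_U$
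along $x_i=0$, which is zero if this is not a branch of an algebraic
curve. Then
$$(1-c_1)\lambda_1+(1-c_2)\lambda_2=0.$$
\end{lem}

\begin{proof}
Near a regular point we can take $\omega_U=dx$. Then $\eta_U$ is a
closed multiple of $dx$, so its poles are leaves. The residue divisor
of a closed rational 1-form has zero class, and the divisor of
$\omega$ has class $-N$; this proves (b). For (c), evaluate
(\ref{div}) at the singular point.
\end{proof}

Parts (a) and (b) hold, with the same proof, on any smooth projective
surface.

\section{Characterization of foliations with a Liouvillian first
integral}

Assume first that $\cf$ has a rational first integral. Only finitely
many invariant curves pass through each point of $X$, so $\cf$ is
defined by a morphism $f:X\to\gp^1$ with connected fibres. Let $D$ be
a general fibre and $\delta=\deg D$. Write $m_C$ for the multiplicity
of a component $C$ in its fibre. The number $\delta$ need not be
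bounded.

\begin{lem}\label{wronski}
Let $C$ be a component of a fibre of $f$ with
$m_C\deg C\leq\delta/2$. Then $(\deg C)/m_C$ is bounded.
\end{lem}

\begin{proof}
Put $m=m_C$, $e=\deg C$ and $\sigma=-C^2$. The fibre is reducible, so
$\sigma\geq1$, and $\sigma$ is bounded by Lemma \ref{basico}. If
$\delta\leq16\sigma m^2$, then $e/m\leq8\sigma$. So we assume
$\delta>16\sigma m^2$.

Let $n$ be the rank of the vector bundle $\mathcal E=f_*\co_X(H)$.
Since $K|_D=K_D$ and $2K\cdot D\leq\delta$, the Riemann--Roch theorem
on $D$ gives
$$3\delta/4\leq n\leq\delta+1.$$
By Kodaira's vanishing theorem $H^1(X,H)=0$. Hence
$H^1(\gp^1,\mathcal E)=0$, and $\mathcal E$ has degree at least $-n$.

For a local basis $s_1,\dots,s_n$ of $\mathcal E$ and a local
trivialization of $H$, consider the Wronskian $\det(v^{i-1}(s_j))$. It
is not identically zero, since the $s_j$ are linearly independent on a
general fibre. As $v$ kills the functions on $\gp^1$, these
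determinants glue to a section of
$$f^*(\det\mathcal E)^{-1}\otimes
\co_X\Big(nH+\tbinom n2K\Big).$$
Its divisor $W$ satisfies
\begin{equation}\label{gradoW}
\deg W\leq n\delta+nH^2+\tbinom n2\deg K\leq\kappa\,\delta^2
\end{equation}
for a bounded number $\kappa$.

Now we estimate the multiplicity of $C$ in $W$. Let $t$ be a local
parameter at $f(C)$, let $P$ be the stalk of $\mathcal E$ at this
point, and let $P_j\subset P$ be the submodule of sections vanishing
to order at least $j$ along $C$. The quotient $P_j/P_{j+1}$ embeds in
$H^0(C,\co_C(H-jC))$, so it has dimension at most $e+j\sigma+1$.

Let $k$ be a positive integer. Since $t^kP\subset P_{km}$, there are a
basis $s_1,\dots,s_n$ of $P$ and integers $0\leq a_i\leq k$ such that
the $t^{a_i}s_i$ form a basis of $P_{km}$. Then
$$\ord_Cs_i\geq m(k-a_i),\qquad
\sum a_i=\dim P/P_{km}\leq km(e+1)+\frac{\sigma k^2m^2}2 .$$
The curve $C$ is invariant, so $v$ does not decrease $\ord_C$.
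Computing the Wronskian in this basis, we get
$$\ord_CW\geq\sum\ord_Cs_i\geq
mk\Big(n-m(e+1)-\frac{\sigma km^2}{2}\Big).$$
We have $n-m(e+1)\geq\delta/4-m\geq\delta/8$. Choose $k$ between
$\delta/(16\sigma m^2)$ and $\delta/(8\sigma m^2)$. Then
$\ord_CW\geq\delta^2/(256\,\sigma m)$, and (\ref{gradoW}) gives
$e/m\leq256\,\sigma\kappa$.
\end{proof}

\begin{pro}\label{racional}
If $\cf$ has a rational first integral, one of the following holds.
\begin{itemize}
\item[(a)] $\cf$ has a rational first integral of bounded degree.
\item[(b)] There is a rational function $R$ of bounded degree such
that $R^{1/12}\omega$ is closed. Moreover, this form is either a
constant multiple of $dw/w$, with $w$ algebraic, or the pull-back of a
holomorphic form on an elliptic curve.
\end{itemize}
In both cases $\cf$ has an integrating form of bounded degree.
\end{pro}

\begin{proof}
Call a fibre {\it thick} if all its multiplicities are at least $24$,
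and {\it thin} otherwise. Where two components $C,C'$ meet, the
quotient of the eigenvalues is $-m_C/m_{C'}$. Fibres are connected and
there are at most $M$ singular points. So the multiplicities in a thin
fibre are at most $24M^M$.

In each thin fibre $f^{-1}(q)$ choose a component that maximizes
$m_C\deg C$, and let $m_q$ be its multiplicity. Call the other
components {\it secondary}. There are at most $M$ secondary components
altogether, and their degrees are bounded by Lemma \ref{wronski}.

Let $h$ be the number of thick fibres and $\varepsilon$ the sum of the
degrees of their components, so that
$0\leq\varepsilon\leq h\delta/24$. Set
$$\chi=2-h-\sum_{\rm thin}\Big(1-\frac1{m_q}\Big).$$
Taking degrees in the equality $N=2D-\sum(m_C-1)C$, we obtain
\begin{equation}\label{orbi}
\chi\delta+\varepsilon=\deg N-
\sum_{C\ {\rm secondary}}\Big(1-\frac{m_C}{m_{f(C)}}\Big)\deg C .
\end{equation}
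The right hand side is bounded.

If $\chi>0$, at most three of the $m_q$ exceed $1$. So $1/\chi$ is
bounded, and hence so is $\delta$.

If $\chi<0$, then $\chi$ is at most $-1/42$, $-1/6$, $-1/2$ or $2-h$,
according as $h=0$, $h=1$, $h=2$ or $h\geq3$. In every case
$\chi\delta+\varepsilon\leq-\delta/42$, so $\delta$ is bounded again.

Thus (a) holds when $\chi\neq0$. Then $\varphi=df/\omega$ has bounded
degree, and $-d\varphi/\varphi$ is an integrating form.

Suppose that $\chi=0$. Then $\varepsilon$ is bounded by (\ref{orbi}).
Put $m_q=\infty$ for the thick fibres. The values $m_q>1$ form one of
the lists
$$(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),
\quad(2,4,4),\quad(2,3,6).$$
Take a coordinate $t$ on $\gp^1$ such that the fibre at infinity is
general, and set
$$\theta_0=\prod_q(t-q)^{-1+1/m_q}\,dt .$$
For the first two lists, $\theta_0$ is a multiple of the logarithmic
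differential of an algebraic function. For the others, it is a
holomorphic form on an elliptic cyclic cover of $\gp^1$.

The function $R=(f^*\theta_0/\omega)^{12}$ is rational. The order of
$f^*\theta_0$ along a component $C$ of $f^{-1}(q)$ is $m_C/m_q-1$.
This number is bounded, and it vanishes unless $C$ is secondary or
lies in a thick fibre. So $R$ has bounded degree and (b) holds.
\end{proof}

For foliations without a rational first integral, the next lemma takes
the place of the Wronskian.

\begin{lem}\label{hodge}
Let $\Delta$ be a simple normal crossing divisor, possibly empty, on a
smooth projective surface $Y$. Let $\theta\neq0$ be a closed rational
1-form, holomorphic outside $\Delta$, which has no rational first
integral. Let $V\subset H^1(Y\setminus\Delta,\gq)$ be a mixed Hodge
substructure with $[\theta]\in V_\gc$. Then some logarithmic form
$\beta\in F^1V_\gc$ satisfies $\beta\wedge\theta\neq0$.
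\end{lem}

\begin{proof}
Suppose not. For $\beta\in F^1V_\gc$, the rational function
$\beta/\theta$ is constant on the leaves, because both forms are
closed. So it is constant, and $F^1V_\gc\subset\gc\theta$. By (D),
there are three possibilities.

If $V=0$, then $\theta$ is the differential of a rational function. If
$V$ has dimension one and type $(1,1)$, then $\theta$ is logarithmic
and its periods form a cyclic group. So it is a multiple of $dw/w$ for
a rational function $w$. If $V$ has dimension two and weight one, then
$\theta$ is holomorphic and its periods form a lattice. So it is the
pull-back of a form on an elliptic curve. In each case there is a
rational first integral, a contradiction.
\end{proof}

\begin{pro}\label{algebraico}
Assume that $\cf$ has an algebraic integrating form $\eta$ and no
rational first integral. Then the sum of the degrees of the
irreducible invariant curves is bounded, and so are the residues
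$c(C)$. In particular, $\eta$ has bounded degree.
\end{pro}

\begin{proof}
By (J), the union $\Sigma$ of the invariant algebraic curves of $X$ is
a curve. Write $\eta=-\frac1k\frac{dR}R$, and normalize $X$ in the
field $\gc(X)(R^{1/k})$. The ramification index over a curve $C$ is
the denominator $e(C)$ of $c(C)$, so the cover is \'etale outside
$\Sigma$. Resolve its singularities, without changing it outside
$\Sigma$, to get $\tau:Y\to X$ such that $\tau^{-1}(\Sigma)$ has
simple normal crossings.

The form $\theta=R^{1/k}\omega$ is closed and rational on $Y$, and its
polar set $\Delta$ lies in $\tau^{-1}(\Sigma)$. Along a curve that
dominates a component $C$ of $\Sigma$, it has order $e(C)(1-c(C))-1$.
Let $\mathcal A$ be the set of components $C$ of $\Sigma$ with
$c(C)<1$. The curves that dominate them are not contained in $\Delta$.

\medskip
{\it Step 1: for $C\in\mathcal A$, the numerator and denominator of
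$c(C)$ are bounded.}

Consider a singular point on $C$. Use the notation of Lemma
\ref{residuos}(c), with $x_1=0$ a branch of $C$, so that $c_1<1$. Then
$\lambda_2\neq0$, and the number
\begin{equation}\label{cociente}
\frac{\lambda_1}{\lambda_2}=-\frac{1-c_2}{1-c_1}
\end{equation}
is rational. It cannot be positive, so $c_2\leq1$.

Suppose that $c_2=1$. The residue of $\theta$ along $x_2=0$ is then a
unit times $x_1^{-c_1}v(x_1)|_{x_2=0}$. This function is not
identically zero and tends to zero with $x_1$. That is impossible,
since the residue of a closed form is locally constant. Hence $c_2<1$.

So the connected component $\Sigma_0$ of $\Sigma$ containing $C$
consists of curves of $\mathcal A$. Suppose that some separatrix at a
point of $\Sigma_0$ is not contained in $\Sigma_0$. Its residue is
zero. Applying (\ref{cociente}) along a chain of components, we see
that $1-c(C)$ is a product of at most $M$ rational numbers with
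numerators and denominators at most $M$, as required.

It remains to exclude that all the separatrices at points of
$\Sigma_0$ lie in $\Sigma_0$. Near a point of $\Sigma_0$, the form
$\theta$ is then a logarithmic form times
$x_1^{1-c_1}x_2^{1-c_2}$, or times $x_1^{1-c_1}$ at a regular point,
with positive exponents. So $\theta$ is holomorphic near
$\tau^{-1}(\Sigma_0)$ and restricts to zero on its components. The
local primitives of $\theta$ that vanish on $\tau^{-1}(\Sigma_0)$ glue
to a holomorphic function $\Phi$ on a neighborhood of it. The branches
of $\Phi=0$ are invariant, so, in a smaller neighborhood,
$\Phi^{-1}(0)=\tau^{-1}(\Sigma_0)$. This set is compact, and therefore
so are the nearby levels of $\Phi$. This contradicts (J).

\medskip
{\it Step 2: the curves of $\mathcal A$ have bounded total degree.}

Let $V$ be the kernel of the restriction map
$$H^1(Y\setminus\Delta,\gq)\longrightarrow
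\bigoplus H^1(\widetilde C\setminus\Delta,\gq),$$
where $\widetilde C$ runs over the curves that dominate a member of
$\mathcal A$. These curves are invariant, so $[\theta]\in V_\gc$. Take
$\beta$ as in Lemma \ref{hodge}. Its restriction to each
$\widetilde C$ is a logarithmic form with zero class, and hence is
zero.

For a local generator $v$ of $\cf$ on $X$, consider the non-zero
meromorphic function $\beta(v)$ on $Y$. It is holomorphic outside
$\tau^{-1}(\Sigma)$. Over a general point of a component $C$ of
$\Sigma$, there are coordinates in which
$\tau(x,y)=(x^{e(C)},y)$, the field $v$ is a unit times
$\partial/\partial y$, and $\beta=b_1\,dx/x+b_2\,dy$ with $b_1,b_2$
holomorphic. So $\beta(v)$ is holomorphic there, and it vanishes on
$x=0$ if $C\in\mathcal A$.

Let $d$ be the degree of $\tau$. The norms of the functions $\beta(v)$
define a non-zero section of $\co_X(dK)$, which vanishes to order at
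least $d/e(C)$ along each $C\in\mathcal A$. Thus
$$\sum_{C\in\mathcal A}\frac{\deg C}{e(C)}\leq\deg K,$$
and the $e(C)$ are bounded by Step 1.

\medskip
Finally, $\deg N=\sum c(C)\deg C$ by Lemma \ref{residuos}(b). The
contribution of $\mathcal A$ to this sum is bounded, and every other
component of $\Sigma$ has $c(C)\geq1$. This bounds the total degree
and the residues of those components as well.
\end{proof}

\begin{pro}\label{lineal}
Assume that $\cf$ has an integrating form, but no algebraic one. Then
it has an integrating form of bounded degree, and the sum of the
degrees of its irreducible invariant curves is bounded.
\end{pro}

\begin{proof}
{\it Step 1: reduction to a linear equation.}

By (CP), $\cf$ is the pull-back of a Riccati foliation with an
integrating form. The map is dominant, since $\cf$ has no rational
first integral. In particular, the base of the ruling is $\gp^1$.

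The normal bundle of a Riccati foliation has degree $2$ on the fibres.
By Lemma \ref{residuos}(a) and (b), some invariant curve is not
contained in a fibre, so the Riccati equation has an algebraic
solution. Sending this solution to $z=\infty$ makes the equation
linear. A second algebraic solution $z_0$ would give the algebraic
integrating factor $1/(z-z_0)$. Hence the algebraic solution is
unique, and therefore rational.

We conclude that there are algebraically independent $t,z\in\gc(X)$,
and rational 1-forms $\alpha,\alpha'$ in the variable $t$, such that
$\cf$ is defined by $\omega'=dz-z\alpha-\alpha'$, and the equation
\begin{equation}\label{edo}
dz=z\alpha+\alpha'
\end{equation}
has no (finite) algebraic solution. By Stein factorization, we can
assume that the general member $G$ of the pencil defined by $t$ is
irreducible. Denote by $G_q$ the member over $q\in\gp^1$. Since
$d\omega'=\alpha\wedge\omega'$, there is an integrating form $\eta$
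with
$$\eta_U=\alpha-du/u,\qquad\mbox{where }\omega'=u\,\omega_U .$$

{\it Step 2: the pencil has bounded degree.}

Call $q\in\gp^1$ {\it essential} if $\alpha$ has at $q$ a multiple
pole, or a simple pole whose residue is not rational. Every component
of $G_q$ is then a pole of $\eta_U$, and hence is invariant. Define
weights as follows:
\begin{itemize}
\item[-] if $q$ is essential, $w_q$ is the order of the pole of
$\alpha$;
\item[-] if $q$ is not essential and all the components of $G_q$ are
invariant, $w_q=1$;
\item[-] otherwise $w_q=1-1/m_q$, where $m_q$ is the least
multiplicity of a non-invariant component of $G_q$.
\end{itemize}

Differentiating $t$ along $\cf$ gives a non-zero section of
$\co_X(K+2G)$. We claim that it vanishes to order at least $mw_q$
along a component $C$ of $G_q$ of multiplicity $m$. Its order is
always at least $m-1$, and at least $m$ if $C$ is invariant. This
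settles the non-essential points. If $q$ is essential, (\ref{div})
shows that $\alpha(v)=\operatorname{div}v+v(u)/u$ has no pole along
the invariant curve $C$, which is the claim in this case. Therefore
\begin{equation}\label{pesos}
\Big(\sum w_q-2\Big)\deg G\leq\deg K .
\end{equation}

Next we show that $\sum w_q\geq5/2$. Essential points exist, because
$\eta$ is not algebraic. By the residue theorem their weights add up
to at least $2$. Non-zero weights are at least $1/2$. So, if
$\sum w_q<5/2$, the essential weights add up to $2$ and all the others
vanish.

Assume this. If $w_q=0$, then $G_q$ has a non-invariant component of
multiplicity one. On the leaves that cross it at general points, $t$
is a local coordinate and $z$ is meromorphic. As $t$ and $z$ are
independent, we get two different meromorphic solutions of (\ref{edo})
at $q$. So all the solutions are meromorphic at every non-essential
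point.

After a projective change of $t$, the set of non-essential points is
$\gc$ or $\gc^*$. The homogeneous equation then has a solution $Q/\psi$,
where $Q$ is rational and, respectively, $\psi=e^{\lambda t}$ with
$\lambda\neq0$, or $\psi=t^\lambda$ with $\lambda\notin\gq$. By
variation of constants, the form $\psi\alpha'/Q$ has no residues at
the non-essential points. We can remove its poles at these points by
subtracting forms $d(Q_1\psi)$ with $Q_1$ rational. What remains is
$\psi\,dt$ times a polynomial, respectively a Laurent polynomial, and
this is also of the form $d(Q_1\psi)$. So (\ref{edo}) has a rational
solution, a contradiction.

Hence $\sum w_q\geq5/2$, and (\ref{pesos}) bounds both $\deg G$ and
$\sum w_q$.

\medskip
{\it Step 3: the invariant curves.}

The pencil has a bounded number of base points, including the
infinitely near ones. By Lemma \ref{basico} we can blow them up and
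assume that $t:X\to\gp^1$ is a morphism, with fibre $G$ of bounded
class.

A vertical invariant curve lies in a reducible fibre or in a fibre
with $w_q\geq1$. The number of reducible fibres is less than the rank
of $\Pic(X)$, so the vertical invariant curves have bounded total
degree. Over an essential point, $\Pol(\eta)$ is at most $w_qG_q$, and
elsewhere it is reduced. It only remains to bound the horizontal
invariant curves.

These are poles of $z$, because (\ref{edo}) has no algebraic solution.
If $z$ has a pole of order $j$ along a horizontal curve $C$, then
$c(C)=j+1$. So the horizontal part $Z$ of $\sum c(C)\,C$ is an
effective integral divisor whose support is the union of the
horizontal invariant curves. It is not zero, since $z$ is not constant
on $G$. By Lemma \ref{residuos}(b), $N-Z$ lies in the subspace
$S\subset\Pic(X)\otimes\gq$ spanned by the vertical curves. In
particular,
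$$Z\cdot G=N\cdot G>0.$$
Thus the number and the coefficients of the components of $Z$ are
bounded. By Lemma \ref{basico}(b), so is $Z^2$.

Every irreducible vertical curve $\Gamma$ has bounded class and
satisfies $0\leq Z\cdot\Gamma\leq Z\cdot G$. The kernel of the
intersection form on $S$ is $\gq G$. So the bounded integers
$(N-Z)\cdot\Gamma$ determine $N-Z$ modulo $G$. In other words,
$$Z=N-V_0-\mu G,$$
where $\mu\in\gq$ and $V_0\in S$ belongs to a finite set that can be
computed from $M$. The equality $Z^2=(N-V_0)^2-2\mu\,N\cdot G$ bounds
$\mu$, and hence $\deg Z$.
\end{proof}

We can now state the main result.

\begin{teo}\label{principal}
There is a computable non-decreasing function $B$ such that, for every
plane foliation $\cf$ of size $M$:
\begin{itemize}
\item[(a)] $\cf$ has a Liouvillian first integral if and only if it
has an integrating form of degree at most $B(M)$.
\item[(b)] If $\cf$ has a Liouvillian but no rational first integral,
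the sum of the degrees of its irreducible invariant algebraic curves
is at most $B(M)$.
\end{itemize}
Consequently, there is an algorithm that decides whether a plane
foliation defined over $\overline{\gq}$ has a Liouvillian first
integral, and computes an integrating factor if it has one.
\end{teo}

\begin{proof}
Parts (a) and (b) follow from (S) and Propositions \ref{racional},
\ref{algebraico} and \ref{lineal}.

Over $\overline\gq$, the reduction of singularities is effective. The
eigenvalues and indices are algebraic numbers, computed from finite
jets. So we can compute $M$. An integrating form of degree at most
$B(M)$ can be written $(P_1\,dx+P_2\,dy)/P_0$, with polynomials $P_i$
of degree at most $B(M)$ and $P_0\neq0$. The conditions $d\eta=0$ and
$d\omega=\eta\wedge\omega$ are polynomial equations in the
coefficients of the $P_i$. Elimination theory decides whether they
have a solution with $P_0\ne0$, and finds one over $\overline\gq$ if
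they do.
\end{proof}

The next two examples show that the bound cannot be transferred to
rational first integrals, and that it cannot depend on the degree
alone.

\begin{exa}
{\rm Lins Neto's foliations of degree four \cite{l-n,gmmp} are given,
in homogeneous coordinates, by
$$(y^3-z^3)(yz-\alpha x^2)\,dx+(z^3-x^3)(xz-\alpha y^2)\,dy
+(x^3-y^3)(xy-\alpha z^2)\,dz .$$
All but finitely many of them have the same size. They have a rational
first integral exactly when $\alpha\in\gq(\sqrt{-3})$, and its degree
is unbounded. In contrast, all of them have the integrating factor
$\big((x^3-y^3)(y^3-z^3)(z^3-x^3)\big)^{-2/3}$. Proposition
\ref{racional} shows that every failure of Poincar\'e's bound for
rational first integrals comes with a factor of this kind.}
\end{exa}

\begin{exa}
{\rm The Riccati equation $dy+(y^2-2xy+2n)\,dx=0$, where $n$ is a
positive integer, defines a foliation of degree $2$. It has the
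solution $H_n'/H_n$, where $H_n$ is the Hermite polynomial, and the
integrating factor $e^{x^2}(H_ny-H_n')^{-2}$.

A second algebraic solution would give a solution $e^{x^2}P$ of
Hermite's equation, with $P$ a non-zero polynomial. Then
$P''+2xP'+(2n+2)P=0$, which is impossible. So, as in Step 1 of
Proposition \ref{lineal}, every integrating form has a pole along the
curve $H_ny=H_n'$, of degree $n+1$.}
\end{exa}

\section{Characterization of foliations with an elementary first
integral}

In this section $\cf$ is defined over $\overline\gq$. Suppose that we
know a closed form $\theta=R^{1/k}\omega$. We can compute a smooth
projective model $\tau:Y\to X$ of the field $\gc(X)(R^{1/k})$ on which
the poles of $\theta$ lie in a simple normal crossing divisor
$\Delta$. Call $\theta$ {\it elementary} if
$\theta=dw_0+\sum\alpha_i\,dw_i/w_i$, with $\alpha_i\in\gc$ and the
$w_i$ algebraic functions. Taking traces and norms, we can then choose
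the $w_i$ in $\gc(Y)$.

\begin{lem}\label{decidir}
{\rm (a)} One can decide whether $\theta$ is elementary.

{\rm (b)} If $\theta$ is holomorphic on $Y$, then $\cf$ has a rational
first integral if and only if the image of
$$H^1(X,\co_X(-N))\longrightarrow H^1(X,\Omega^1_X)=\Pic(X)\otimes\gc$$
contains a non-zero rational class. This condition is decidable.
\end{lem}

\begin{proof}
(a) For a form on a curve over $\overline\gq$, the question is decided
by the algorithm for the integration of algebraic functions
\cite{ris,tra}. We reduce to that case.

Let $\Lambda(Y)=F^1\cap H^1(Y\setminus\Delta,2\pi i\,\gq)$. This space
is spanned by the forms $dw/w$, where $w$ is a unit on
$Y\setminus\Delta$. If $\theta$ is elementary, we can take the
$\alpha_i$ linearly independent over $\gq$, and then residues show
that the $w_i$, $i\geq1$, are such units. So $\theta$ is elementary if
and only if $[\theta]\in\Lambda(Y)\otimes\gc$.

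The same criterion holds on a smooth hyperplane section $\Gamma$
transversal to $\Delta$. The map
$H^1(Y\setminus\Delta,\gq)\to H^1(\Gamma\setminus\Delta,\gq)$ is
injective, by Lefschetz's theorem and because $\Gamma$ meets every
component of $\Delta$. By strictness, the preimage of
$\Lambda(\Gamma)$ is $\Lambda(Y)$. Hence $\theta$ is elementary if and
only if $\theta|_\Gamma$ is.

(b) If $f:X\to\gp^1$ is a first integral, the class of a fibre comes
from $H^1(\gp^1,\Omega^1_{\gp^1})$, so it lies in the image.

Conversely, let $\xi\neq0$ be a rational class in the image. It has a
Dolbeault representative which is locally a multiple of $\omega_U$. As
in Bott's vanishing theorem, $\xi^2=0$ and $\tau^*\xi\cup[\theta]=0$.
Let $V\subset H^1(Y,\gq)$ be the kernel of the cup product with
$\tau^*\xi$. It is a Hodge substructure and $[\theta]\in V_\gc$.

For a holomorphic form $\beta\in V_\gc$, the real class of
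$i\beta\wedge\bar\beta$ has square zero and is orthogonal to
$\tau^*\xi$. By the Hodge index theorem, it is a multiple of
$\tau^*\xi$. This also applies to $\theta$, so
$\int_Y\beta\wedge\bar\beta\wedge\theta\wedge\bar\theta=0$, that is,
$\beta\wedge\theta=0$. By Lemma \ref{hodge}, there is a rational first
integral.

Coherent cohomology on $X$, and the classes of $L$ and the $E_i^*$,
can be computed over a number field. So the condition is a question of
linear algebra over $\gq$.
\end{proof}

\begin{teo}\label{elemental}
There is an algorithm that decides whether a plane foliation defined
over $\overline\gq$ has an elementary first integral.
\end{teo}

\begin{proof}
If $\cf$ has no rational first integral and $\varphi\omega$ is closed
for a rational function $\varphi\ne0$, then $\varphi$ has bounded
degree by Proposition \ref{algebraico}. Compute a number $B_1$ that
bounds the degree of $\varphi^{12}$ in this situation, and also the
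degrees in Proposition \ref{racional}. The searches below are
elimination problems.

\begin{itemize}
\item[1.] If $\cf$ has a rational first integral of degree at most
$2B_1$, answer yes.

\item[2.] Otherwise, look for a rational function $R\neq0$ of degree
at most $B_1$ such that $R^{1/12}\omega$ is closed. It is unique up to
a constant factor, since the quotient of two such functions is
constant on the leaves. If it exists, set $\theta=R^{1/12}\omega$ and
go to Step 4.

\item[3.] If it does not exist, then $\cf$ has no rational first
integral and is not defined by a closed rational form. The difference
of two distinct integrating forms would be such a form, so there is at
most one. Look for it using Theorem \ref{principal}. If there is none,
or if it is not algebraic, answer no; this is correct by (PS).
Otherwise it gives a closed form $\theta=R^{1/k}\omega$.

\item[4.] Answer yes if $\theta$ is elementary, or if $\theta$ is
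holomorphic on $Y$ and the condition of Lemma \ref{decidir}(b) holds.
Otherwise answer no.
\end{itemize}

A positive answer is clearly correct. Suppose that $\cf$ has an
elementary first integral and that we reach Step 4.

If $\cf$ has a rational first integral, then, by Step 1 and the
uniqueness in Step 2, $\theta$ is a constant multiple of the form of
Proposition \ref{racional}(b). So it is elementary or holomorphic, and
the answer is yes.

If $\cf$ has no rational first integral, (PS) gives a non-zero
elementary form that defines $\cf$. Its quotient by $\theta$ is an
algebraic function which is constant on the leaves, and hence
constant. So $\theta$ is elementary, and the answer is again yes.
\end{proof}

\begin{rem}
{\rm We have not tried to optimize $B$, and the algorithms are not
meant to be practical. Theorem \ref{principal} says nothing about the
invariant curves of a foliation that has no Liouvillian first
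integral; the algorithms do not need a bound for them.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{ara} S.~Yu. Arakelov, Families of algebraic curves with fixed
degeneracies, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 35} (1971).

\bibitem{brun} M. Brunella, {\it Birational geometry of foliations},
IMPA Monographs 1, Springer, 2015.

\bibitem{car} M. Carnicer, The Poincar\'e problem in the nondicritical
case, {\it Ann. of Math.} {\bf 140} (1994).

\bibitem{c-c} G. Ch\`eze and T. Combot, Symbolic computations of first
integrals for polynomial vector fields, {\it Found. Comput. Math.}
{\bf 20} (2020).

\bibitem{clp} G. Cousin, A. Lins Neto and J.~V. Pereira, Toward
effective Liouvillian integration, {\it Ann. Sci. \'Ec. Norm.
Sup\'er.} {\bf 55} (2022).

\bibitem{c-p} G. Cousin and J.~V. Pereira, Transversely affine
foliations on projective manifolds, {\it Math. Res. Lett.} {\bf 21}
(2014).

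\bibitem{dar} G. Darboux, M\'emoire sur les \'equations
diff\'erentielles alg\'ebriques du premier ordre et du premier
degr\'e, {\it Bull. Sci. Math.} {\bf 2} (1878).

\bibitem{del} P. Deligne, Th\'eorie de Hodge II, {\it Publ. Math.
IH\'ES} {\bf 40} (1971).

\bibitem{fgm} A. Ferragut, C. Galindo and F. Monserrat, On the
computation of Darboux first integrals of a class of planar polynomial
vector fields, arXiv:1808.03512.

\bibitem{gm} C. Galindo and F. Monserrat, On the characterization of
algebraically integrable plane foliations, arXiv:0812.2434.

\bibitem{gm2} C. Galindo and F. Monserrat, The Poincar\'e problem,
algebraic integrability and dicritical divisors, arXiv:1110.2973.

\bibitem{gmmp} A. Guillot, L.~G. Mendes, W. Mendson and L. Puchuri,
Explicit integration, birational models and symmetries of Lins Neto's
exceptional families of foliations, arXiv:2608.21954.

\bibitem{jou} J.-P. Jouanolou, {\it \'Equations de Pfaff
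alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{l-n} A. Lins Neto, Some examples for the Poincar\'e and
Painlev\'e problems, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 35}
(2002).

\bibitem{per} J.~V. Pereira, Vector fields, invariant varieties and
linear systems, {\it Ann. Inst. Fourier} {\bf 51} (2001).

\bibitem{p-sv} J.~V. Pereira and R. Svaldi, Effective algebraic
integration in bounded genus, {\it Algebr. Geom.} {\bf 6} (2019).

\bibitem{poi} H. Poincar\'e, Sur l'int\'egration alg\'ebrique des
\'equations diff\'erentielles du premier ordre et du premier degr\'e,
{\it Rend. Circ. Mat. Palermo} {\bf 5} (1891) and {\bf 11} (1897).

\bibitem{p-s} M.~J. Prelle and M.~F. Singer, Elementary first
integrals of differential equations, {\it Trans. Amer. Math. Soc.}
{\bf 279} (1983).

\bibitem{ris} R.~H. Risch, The solution of the problem of integration
in finite terms, {\it Bull. Amer. Math. Soc.} {\bf 76} (1970).

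\bibitem{sei} A. Seidenberg, Reduction of singularities of the
differential equation $A\,dy=B\,dx$, {\it Amer. J. Math.} {\bf 90}
(1968).

\bibitem{sin} M.~F. Singer, Liouvillian first integrals of
differential equations, {\it Trans. Amer. Math. Soc.} {\bf 333}
(1992).

\bibitem{tra} B.~M. Trager, {\it Integration of algebraic functions},
Ph.D. thesis, MIT, 1984.

\bibitem{wal} S. Walcher, On the Poincar\'e problem, {\it J.
Differential Equations} {\bf 166} (2000).

\bibitem{zha} S. Zhang, Admissible pairing on a curve, {\it Invent.
Math.} {\bf 112} (1993).

\end{thebibliography}

\end{document}
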